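# Extension of multiply twisted pluricanonical forms on compact Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chi, Wang and Wang extended multiply twisted pluricanonical forms from a smooth divisor in a projective manifold, assuming a curvature inequality. We prove their theorem on every compact Kähler manifold, and we replace the curvature inequality by a weaker numerical condition. For $m\ge2$ on a non-uniruled manifold, no such condition is needed. The main step also answers a question of Cao and Păun on Lelong numbers of Kähler adjoint classes.

## 1. Introduction

Let $X$ be a connected compact complex manifold of dimension $n$, and let $D=\{s=0\}$ be a smooth divisor. Let $(L_j,e^{-\varphi_j})$, $1\le j\le m$, be line bundles with singular metrics of semipositive curvature. Assume that no $\varphi_j$ is identically $-\infty$ on a component of $D$. Put
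$$M=m(K_X+D)+\sum_jL_j,\qquad \varphi=\frac1m\sum_j\varphi_j,\qquad I_j=\mathcal I(\varphi_j|_D).$$

### Previous results

Chi–Wang–Wang [CWW], refining work of Siu, Păun and Varolin [Siu, Pă, V], proved that sections of $M|_D\otimes I_1\cdots I_m$ extend to $X$ under two hypotheses:

- $X$ is projective.
- $\mathcal O(D)$ has a metric $h_D$ with quasi-psh weights such that $|s|_{h_D}$ is bounded and $\mu\Theta_{\varphi_j}\ge\Theta_{h_D}$ for some $\mu>0$ and all $j$.

The strongest related results known to me are the following.

- For $m=1$, there are Kähler extension theorems of Cao–Demailly–Matsumura [CDM] and Zhou–Zhu [ZZ].
- In the projective setting, Berndtsson–Păun [BP2] give quantitative results for families, and Demailly–Hacon–Păun [DHP] treat plt pairs. Cao–Păun [CP] treat dlt pairs $(Y,\Delta)$ with $K_Y+\Delta$ nef and $K_Y+(1-\delta)\Delta$ pseudoeffective.
- Li–Păun–Wang–Zhou [LPWZ] proved invariance of plurigenera for smooth Kähler families. Liu–Wan [LW] allow relative normal crossing boundaries and smooth semipositive twists; see also Hu–Liu [HL]. In these results the divisor is a fibre of a smooth family.

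### New results

Write $L^{1+}$ for the functions that are, near each point, in $L^r$ for some $r>1$. A bar denotes integral closure.

**Theorem 1.** *Let $X$ be compact Kähler. Assume one of the following.*

- **(A)** *For some $\delta>0$, every $L_j-\delta D$ is pseudoeffective.*
- **(B)** *$m\ge2$, and $K_X+(1-\delta)D$ is pseudoeffective for some $\delta>0$.*
- **(C)** *$m\ge2$, and $\frac1mM$ has a semipositive metric $e^{-\psi^\sharp}$ with $e^{\psi^\sharp-\varphi}|s|^{-2}\in L^{1+}$.*

*Then every $\sigma\in H^0\big(D,M|_D\otimes\overline{I_1\cdots I_m}\big)$ extends to a section of $M$ on $X$.*

Case (A) contains the theorem of [CWW] and removes projectivity. Its hypothesis is strictly weaker already on projective surfaces. Let $D+D'$ be a connected two-component fibre of a map to a curve, and let $L_j$ be the pullback of an ample bundle. Then (A) holds. But a semipositive metric on $L_j$ that restricts to $D$ has zero Lelong number along $D'$. The hypothesis of [CWW] would therefore give $(\mu L_j-D)\cdot D'\ge0$, which is false.

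Case (B) requires neither nefness nor any relation between $L_j$ and $D$. By [Ou], it applies whenever $X$ is not uniruled. In particular, on such a manifold
$$H^0(X,m(K_X+D))\longrightarrow H^0(D,mK_D)$$
is surjective for every smooth $D$ and every $m\ge2$.

One cannot take $\delta=0$ in (A) or (B): consider $X=\mathbb P^1$, $D=0+\infty$, $L_j=0$. One cannot take $m=1$ in (B): consider a point on an elliptic curve.

**Theorem 2.** *Let $(X,\omega)$ be compact Kähler, $\beta$ a smooth closed real $(1,1)$-form, and $\xi$ a $\beta$-psh function. Let $\alpha$ represent $c_1(K_X)+\{\beta\}$. Suppose that $e^{\psi^\sharp-\xi}\in L^{1+}$ for some $\alpha$-psh function $\psi^\sharp$. Let $\psi_{\min}$ be $\alpha$-psh with minimal singularities.*

*Then for every $k>0$ there is $\varepsilon>0$ such that $e^{k(\psi-\psi_{\min})}\in L^1$ for all $(\alpha+\varepsilon\omega)$-psh functions $\psi$ with $e^{\psi-\xi}\in L^1$.*

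*In particular, if $e^{-\xi}\in L^1$ and $\{\alpha\}$ is pseudoeffective, then the Lelong numbers of the minimal currents in $\{\alpha+\varepsilon\omega\}$ converge, as $\varepsilon\downarrow0$, to those of the minimal current in $\{\alpha\}$.*

For projective klt pairs the last statement is due to [OAI] in the nef case and to [CP] in general. The case of Kähler klt pairs is the question posed in [CP, §4].

The non-projective cases rely on the recent results [HX, Ou, CH], quoted in (F5) and (F6) below. Theorem 1 for projective $X$ does not: case (A) needs no minimal model theory, and [BCHM] suffices for (B) and (C).

Section 3 adapts the method of approximate solutions from [CDM], also used in [CP]. Section 4 follows the tower argument of [Pă, CWW]. The use of canonical models and orthogonality comes from [LPWZ, LW]. Theorem 2 is inspired by the argument of [OAI] as presented in [CP]. We replace its extremal sections by a convexity inequality, in the spirit of Berndtsson and Lempert.

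## 2. Conventions and quoted results

We use $dd^c=\frac i{2\pi}\partial\bar\partial$. Fix smooth volume forms and smooth metrics on all line bundles, with $|s|\le1/2$. A *weight* on an $\mathbb R$-line bundle with reference curvature $\theta$ is a $\theta$-psh function. We identify functions with their pullbacks under modifications. For an ideal $I$ with local generators $f_i$, put $|I|^2=\sum|f_i|^2$.

Put $L^{1-}=\bigcap_{r<1}L^r_{\rm loc}$. By Hölder's inequality, a weighted geometric mean of $L^{1-}$ functions is in $L^{1-}$, and it is in $L^{1+}$ if one factor is. For densities of measures, both classes are invariant under modifications, because small negative powers of a Jacobian are integrable.

Let $\operatorname{ord}_P$ denote the generic Lelong number along a prime divisor $P$, with $\operatorname{ord}_P\log|s_P|^2=1$. We use two elementary facts:
$$e^{-\phi}\le e^{-\chi}+e^{(\chi-(1+c)\phi)/c}\qquad(c>0),\tag{2.1}$$
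$$e^{\psi-\phi}\in L^1_{\rm loc}\ \Longrightarrow\ \operatorname{ord}_P\psi\ge\operatorname{ord}_P\phi-1\qquad(\psi,\phi\text{ quasi-psh}).\tag{2.2}$$
For the first, distinguish $\chi\le\phi$ from $\chi>\phi$. For the second, apply Jensen's inequality on the boundaries of tubes around $P$.

**(F1) Skoda integrability and strong openness [GZ].** If $\phi$ is quasi-psh, then locally $e^{-b\phi}$ is integrable for small $b>0$. On a compact Kähler manifold, $b$ and the integral are uniform over $A\omega$-psh functions with supremum $0$, for fixed $A$. If $f$ is holomorphic and $|f|^2e^{-\phi}\in L^1_{\rm loc}$, then locally $|f|^2e^{-p\phi}\in L^1$ for some $p>1$.

**(F2) Approximation [D1].** On a relatively compact open subset of a Kähler manifold, a $\theta$-psh function $\phi$ has approximations $\phi\le\phi_\nu\le C$ such that
$$\theta+dd^c\phi_\nu\ge-o(1)\omega,\qquad \phi_\nu=\tfrac1\nu\log|\mathcal I(\nu\phi)|^2+O(1).$$
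The remainder is smooth on a log resolution. In particular $e^{\nu(\phi_\nu-\phi)}\in L^1_{\rm loc}$.

For $0<\delta\le1$, a *$\delta$-pair* on a line bundle $G$ is a pair of weights $(\phi,\phi^\flat)$ with
$$\phi^\flat\le\phi,\qquad\phi^\flat=\phi'+\delta\log|s|^2,$$
where $\phi'$ is a weight on $G-\delta D$.

**(F3) Ohsawa–Takegoshi–Manivel [D2].** On a Stein manifold, let $(\phi,\phi^\flat)$ be a $\delta$-pair with $\phi,\phi'$ smooth. Every square-integrable section $f$ of $K_D+G$ has an extension $S$ with
$$\int\frac{|S|^2e^{-\phi}}{|s|^2(2+\phi-\phi^\flat)^2}\le C_\delta\int_D|f|^2e^{-\phi}.\tag{2.3}$$
This is the cited theorem for the metric $h$ on $\mathcal O(D)$ defined by $\delta\log|s|_h^2=\phi^\flat-\phi-2$.

Locally, for any weight $\phi$, a germ $f$ on $D$ with $|f|^2e^{-\phi}$ integrable has an extension $S$ with $|S|^2e^{-\phi}|s|^{-2}(\log|s|)^{-2}$ integrable. On components where $f\equiv0$, we read $|f|^2e^{-\phi}$ as zero.

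**(F4) Hörmander's estimate with error [D3].** Let $(W,\omega)$ be Kähler and admit a complete Kähler metric. Let a smooth Hermitian line bundle satisfy $\Theta+\varepsilon\omega>0$. A $\bar\partial$-closed $(n,1)$-form $v$ with $N=\int|v|^2_{\Theta+\varepsilon\omega}<\infty$ can be written as $v=\bar\partial f+v'$, where $\|f\|^2+\varepsilon^{-1}\|v'\|^2\le CN$ and $C$ is universal.

**(F5) Canonical models [HX, Theorem 1.1(2)].** Let $Y$ be a compact Kähler manifold, $B$ a simple normal crossing divisor with coefficients in $[0,1)$, and $\beta'$ a smooth closed semipositive form. If $K_Y+B+\beta'$ is big, it has a good log terminal model.

Consequently there are bimeromorphic morphisms $q:Y'\to Y$ and $g:Y'\to Z$ such that
$$q^*(K_Y+B+\beta')\equiv g^*\omega_Z+N.$$
Here $(Z,\omega_Z)$ is a normal compact Kähler space, $Y'$ is smooth, and $g$ is projective, so $Y'$ is Kähler. The divisor $N$ is effective, and both $N$ and $K_{Y'/Y}$ are $g$-exceptional.

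**(F6) The MRC fibration [CH, Ou].** A compact Kähler manifold has a smooth Kähler modification with a projective surjective morphism, with connected fibres, onto a non-uniruled compact Kähler manifold $R$, possibly a point. The bundle $K_R$ is pseudoeffective.

**(F7) $m$-Bergman metrics [BP1, Theorem 0.1 and Proposition 0.2; C].** Let $g:X\to R$ be such a morphism, and let $m\xi$ be a weight on a line bundle $L$. On general fibres put
$$e^{\psi}=\sup\Big\{|S|^{2/m}:S\in H^0(X_y,mK_{X_y}+L),\ \int_{X_y}|S|^{2/m}e^{-\xi}\le1\Big\}.$$
If this is nonzero on a set of positive measure, then $\psi$ agrees almost everywhere with a weight on $K_{X/R}+\frac1mL$. Moreover, a germ $f$ on a smooth fibre with $|f|^{2/m}e^{-\xi}$ integrable extends to a germ on $X$ with the same property.

Finally, let $\sigma$ be as in Theorem 1 and put $\tau=\frac1m\log|\sigma|^2$. Since $|\sigma|\le C\prod|I_j|$ locally, Hölder's inequality gives $e^{\tau-\varphi}\in L^1_{\rm loc}(D)$. By (F1), on each compact subset of $D$ there is $p>1$ with
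$$|\sigma|^2e^{-p((m-1)\tau+\varphi)}\in L^1.\tag{2.4}$$

## 3. Gluing local extensions

**Lemma 3.** *Let $W$ be Kähler, $D\subset W$ a smooth divisor, and $W'\Subset W$ a holomorphically convex open set. Let $(\phi,\phi^\flat)$ be a $\delta$-pair on $G$, and let $\sigma\in H^0(D,K_D+G)$. Suppose that, for some $a>0$, $\sigma$ has local extensions $S_i$ with*
$$|S_i|^2e^{-(1+2a)\phi}|s|^{-2+2a\delta}\in L^1_{\rm loc}.\tag{3.1}$$
*Then $\sigma$ has an extension $S$ on $W'$ with $(S-S_i)/s\in\mathcal I(\phi)$.*

*Proof.* Cover $\overline{W'}$ by finitely many small balls $U_i$, with $S_i$ defined near $\overline{U_i}$. Away from $D$ we may take $S_i=0$.

Put $c_{ij}=(S_i-S_j)/s$. By (3.1), Hölder's inequality and the integrability of $|s|^{-\delta}$, we have $c_{ij}\in\mathcal I(\phi)$. By (F1), there is $0<\eta<1$ such that $|c_{ij}|^2e^{-\phi-3\eta\phi^\flat}$ is integrable.

We must show that $(c_{ij})$ vanishes in $H^1(W',(K+G)\otimes\mathcal I(\phi))$. Coherent cohomology of a holomorphically convex manifold is Hausdorff (see [CDM, §2]). So it suffices to approximate $(c_{ij})$ by coboundaries.

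Choose a partition of unity $(\rho_i)$ and put $u=\sum\rho_iS_i/s$. Off $D$, the form $v=\bar\partial u$ equals $\sum_i\bar\partial\rho_i\wedge c_{ij}$ on $U_j$.

Take approximations $\phi_\nu,\phi'_\nu$ from (F2), and put $\phi_\nu^\flat=\phi'_\nu+\delta\log|s|^2$. After subtracting a constant, all these functions are nonpositive. They are smooth off an analytic set $\Sigma_\nu\supset D$. For $t>0$ and $c=3/\nu\le\min(a,\eta)$, set
$$x=\phi^\flat_\nu-\phi_\nu+t,\qquad \chi=(1+c)\phi_\nu+\eta\log(1+e^x).$$
Then $(1+c)\phi\le\chi\le\eta(t+1)$. For suitable $\varepsilon_\nu\to0$,
$$\Theta_G+dd^c\chi\ge-\varepsilon_\nu\omega+\frac{\eta e^x}{(1+e^x)^2}\,dx\wedge d^cx.$$
Since $\phi^\flat\le\phi$, we also have
$$\chi-(1+c)\phi\le2(\phi_\nu-\phi)+(\phi'_\nu-\phi')+C_t.$$
Hence (2.1) and (F2) give $\mathcal I(\chi)\subset\mathcal I(\phi)$.

On $\{x\ge-1\}$ we have $1\le C_t|s|^{2a\delta}e^{-a\phi}$. On $\{x\le0\}$ we have $1\le e^{-2\eta(t+\phi^\flat)}$. Therefore, uniformly in $\nu$,
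$$\int_{\{x\ge-1\}}|u|^2e^{-\chi}\le C_t,\qquad\int_{\{x\le0\}}|v|^2e^{-\chi}\le Ce^{-2\eta t}.$$

Let $\varrho$ be a cutoff equal to $1$ on $(-\infty,-1]$ and $0$ on $[0,\infty)$. The manifold $W'\setminus\Sigma_\nu$ admits a complete Kähler metric. Apply (F4), with $\varepsilon=2\varepsilon_\nu$, to
$$\bar\partial(\varrho(x)u)=\varrho'(x)\bar\partial x\wedge u+\varrho(x)v.$$
This writes the form as $\bar\partial f+v'$, with $f\in L^2(e^{-\chi})$ and
$$\|v'\|_\chi^2\le\varepsilon_\nu C_t+Ce^{-2\eta t}.$$
Choose $\nu=\nu(t)$ so that the first term is at most $e^{-2\eta t}$.

The form $w=(1-\varrho(x))u+f$ lies in $L^2(e^{-\chi})$ and satisfies $\bar\partial w=v-v'$. On $(U_i\cap W')\setminus\Sigma_\nu$, Hörmander's theorem gives $w_i$ with $\bar\partial w_i=v'$ and $\|w_i\|_\chi^2\le Ce^{-2\eta t}$. Thus $\|w_i\|_{L^2}^2\le Ce^{-\eta t}$.

The forms $h_i=u-S_i/s-w-w_i$ are holomorphic and lie in $L^2(e^{-\chi})$. They extend across $\Sigma_\nu$ and belong to $\mathcal I(\phi)$. Finally,
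$$h_j-h_i=c_{ij}+w_i-w_j\longrightarrow c_{ij}$$
locally uniformly as $t\to\infty$. ∎

## 4. Projective morphisms

Let $g:W\to U$ be a projective morphism from a Kähler manifold to a Stein space, and let $D\subset W$ be a smooth divisor. Let $U'\Subset U''\Subset U$ be Stein open sets, with preimages $W'$ and $W''$.

**Lemma 4.** *The extension statement (2.3) holds on $W''$ for every $\delta$-pair.*

*Proof.* Let $H$ be the divisor of a general section of a sufficiently relatively ample bundle. Then $H$ is smooth and $W''\setminus H$ is Stein. By Fubini's theorem, we may assume that $\phi^\flat$ is finite almost everywhere on $H$.

On a Stein exhaustion of $W''\setminus H$, approximate $\phi,\phi'$ from above by smooth weights $\tilde\phi_\nu,\phi'_\nu$. Let $\phi_\nu$ be a regularized maximum of $\tilde\phi_\nu$ and $\phi'_\nu+\delta\log|s|^2$, with regularization parameter tending to zero. Then $\phi_\nu\ge\phi$ and $\phi_\nu\to\phi$. By (F3), we obtain extensions $S_\nu$.

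Since $(2+y)^2\le4e^y$ for $y\ge0$, the functions $|S_\nu|^2e^{\phi^\flat}$ are bounded in $L^1_{\rm loc}$. By (F1), the $S_\nu$ are locally bounded in some $L^r$, $r>0$, so they form a normal family. By Fatou's lemma, a limit $S$ satisfies (2.3).

It remains to cross $H$. On almost every small transversal disc, $|S|^2e^{\phi^\flat}$ is integrable and $\phi^\flat$ is finite at the centre. On such a disc $S$ lies in some $L^r$, so it is meromorphic. If it had a pole of order $k\ge1$, the circle means of $|z^kS|^2e^{\phi^\flat}$ would be bounded below by a positive constant, contradicting integrability. Hence $S$ is holomorphic. ∎

**Proposition 5.** *Let $L_j,\varphi_j,\sigma$ be data as in §1, defined on $W$, with $\sigma\in\overline{I_1\cdots I_m}$. Assume that each $\varphi_j$ belongs to a $\delta$-pair $(\varphi_j,\varphi_j^\flat)$. Then $\sigma$ has an extension $S$ on $W'$ such that, near each point,*
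$$|S|^{2/m}e^{-p\varphi}|s|^{-2}\in L^{1-}\quad\text{for some }p>1.\tag{4.1}$$

*Proof.* Work on a connected component of $W''$. If $\sigma\equiv0$ there, take $S=0$. Otherwise put $M_j=K_W+D+L_j$.

Choose a relatively ample bundle $A$ with the following properties near $\overline{W''}$. It is generated by finitely many sections $S_{0,i}$. For $0\le r<m$, the sheaf
$$(A+M_1+\dots+M_r)|_D\otimes I_1\cdots I_r$$
is generated by finitely many sections $t_{r,i}$, where $t_{0,i}=S_{0,i}|_D$.

For $k=qm+r$ we construct inductively sections $S_{k,i}$ of $qM+A+M_1+\dots+M_r$ extending $\sigma^qt_{r,i}$. Put $\phi_k=\log\sum_i|S_{k,i}|^2$.

Let $j\in\{1,\dots,m\}$ be congruent to $k$ modulo $m$. The prescribed values on $D$ satisfy
$$\sum_i|\sigma^qt_{r,i}|^2\le C|I_j|^2e^{\phi_{k-1}}$$
locally, with $C$ independent of $q$. For $r=0$ this uses $|\sigma|\le C\prod|I_j|$. Apply Lemma 4 to the pair $(\phi_{k-1}+\varphi_j,\ \phi_{k-1}+\varphi_j^\flat)$. It gives the $S_{k,i}$, together with a bound independent of $k$:
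$$\int_{W''}e^{\phi_k-\phi_{k-1}-\varphi_j}|s|^{-2}(2+\varphi_j-\varphi_j^\flat)^{-2}\le C.$$

Put $\psi_q=\phi_{qm}/(qm)$ and $w=\prod_j(2+\varphi_j-\varphi^\flat_j)^{-2/m}$. Hölder's inequality gives
$$\int_{W''}e^{\psi_q-\varphi}|s|^{-2}w\le C.$$
All powers of $1/w$ are locally integrable. Thus $e^{\psi_q/2}$ is bounded in $L^1_{\rm loc}$, and the $\psi_q$ are locally uniformly bounded above. Also $\psi_q|_D\to\tau$.

A subsequence therefore converges in $L^1_{\rm loc}$ to a weight $\Phi$ on $\frac1mM$. Since $\Phi\ge\limsup\psi_q$ everywhere, $\Phi|_D\ge\tau$. By Fatou's lemma, $e^{\Phi-\varphi}|s|^{-2}\in L^{1-}$.

On $G=M-K_W-D$ use the $\delta$-pair
$$\phi=(m-1)\Phi+\varphi,\qquad\phi^\flat=(m-1)\Phi+\tfrac1m\textstyle\sum\varphi_j^\flat.$$
By (2.4) and (F3), there are local extensions with $|S_i|^2e^{-p\phi}|s|^{-2}(\log|s|)^{-2}$ integrable, for some $p>1$. Lemma 3 gives an extension $S$. By strong openness, $|S|^2e^{-p\phi}|s|^{-2}\in L^{1-}$ near each point, after decreasing $p>1$. Now (4.1) follows from
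$$|S|^{2/m}e^{-(1+\frac{p-1}m)\varphi}|s|^{-2}\le C\big(|S|^2e^{-p\phi}|s|^{-2}\big)^{\frac1m}\big(e^{\Phi-\varphi}|s|^{-2}\big)^{1-\frac1m}.\qquad∎$$

## 5. A convexity inequality

Let $Y$ be a compact Kähler manifold of dimension $n$. Let $\theta\ge0$ be a smooth closed form with $v=\int\theta^n>0$. For bounded $\theta$-psh $u$, put
$$\theta_u=\theta+dd^cu,\qquad \mathrm{MA}(u)=\frac{\theta_u^n}v,\qquad E(u)=\frac1{(n+1)v}\sum_{i=0}^n\int u\,\theta_u^i\wedge\theta^{n-i}.$$
We use standard pluripotential theory as in [GZe].

Let $\Omega$ be a measure with density in $L^{1+}$ and integrable logarithmic density. Assume that
$$dd^c\log\Omega=c'\theta+\rho-\rho',$$
where $c'\ge0$ and $\rho,\rho'$ are closed positive currents. For $t\ge0$, let $w_t$ be bounded functions, $1$-Lipschitz in $t$, such that $w_{\operatorname{Re}z}(y)$ is $\theta$-psh in $(y,z)$. Fix $c>0$ and put
$$\Lambda=c+c',\qquad\Omega_t=e^{-cw_t}\Omega,\qquad\kappa=\frac1v\int\rho\wedge\theta^{n-1},$$
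$$\mathcal F(t)=\sup_u\Big(E(u)-\frac1\Lambda\log\int e^{\Lambda u}\Omega_t\Big).$$

**Lemma 6.** *For $T\ge1$,*
$$\mathcal F(T)-\mathcal F(0)\ge T\big(\mathcal F(1)-\mathcal F(0)-2n\kappa/\Lambda\big).$$

*Proof.* **The Kähler case.** Suppose that $\theta>0$. Define
$$\mathcal H_t(\psi)=\int\log\frac{\mathrm{MA}(\psi)}{e^{\Lambda\psi}\Omega_t}\,\mathrm{MA}(\psi).$$
Jensen's inequality and $E(u)-E(\psi)\le\int(u-\psi)\mathrm{MA}(\psi)$ give
$$\mathcal F(t)\le E(\psi)+\mathcal H_t(\psi)/\Lambda.\tag{5.1}$$

For $t=0,T$, let $u_t$ be the continuous solution of $\mathrm{MA}(u_t)=e^{\Lambda u_t}\Omega_t$. Then $\mathcal F(t)=E(u_t)$. The comparison principle gives $|u_T-u_0|\le T$.

Approximate the densities of $\mathrm{MA}(u_t)$ in some $L^r$, $r>1$, by smooth positive probability densities. Yau's theorem and Kołodziej's stability theorem give smooth Kähler potentials $\psi_0,\psi_T$ with
$$\|\psi_t-u_t\|_\infty=o(1),\qquad\mathcal H_t(\psi_t)=o(1)\qquad(t=0,T).$$
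Join them by Chen's geodesic $\psi_t$. It has bounded complex Hessian, $|\dot\psi_t|\le1+o(1)$, and $E(\psi_t)$ is affine.

For a smooth closed form $\zeta$, put
$$E^\zeta(\psi)=\frac1v\sum_{i=0}^{n-1}\int\psi\,\zeta\wedge\theta_\psi^i\wedge\theta^{n-1-i}.$$
The Mabuchi functional is convex and continuous along such a geodesic, by Berman–Berndtsson [BB]. Up to an affine function of $t$, it equals
$$\mathcal M(t)=\int\log\frac{\mathrm{MA}(\psi_t)}{dV}\,\mathrm{MA}(\psi_t)+E^{dd^c\log dV}(\psi_t).$$

If $f_t$ is jointly $\zeta$-psh, put $J_f(t)=\int f_t\,\mathrm{MA}(\psi_t)+E^\zeta(\psi_t)$. On the strip $0<\operatorname{Re}z<T$,
$$dd^cJ_f=\frac1v\int_Y(\zeta+dd^cf)\wedge(\theta+dd^c\psi)^n\ge0.$$
Write $\Omega=e^{f-f'}dV$, with $\rho=\zeta+dd^cf$ and $\rho'=\zeta'+dd^cf'$. The functions $J_f,J_{f'},J_w$ are continuous, because $\mathrm{MA}(\psi_t)$ is weakly continuous with uniformly bounded density. Hence they are convex.

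Since $dd^c\log dV=c'\theta+\zeta-\zeta'$, we have
$$\mathcal H_t(\psi_t)+J_f(t)=\mathcal M(t)+cJ_w(t)+J_{f'}(t)-\Lambda(n+1)E(\psi_t).$$
The right side is convex. Integration by parts gives
$$J_f(t)-J_f(0)=\frac1v\sum_{i=0}^{n-1}\int(\psi_t-\psi_0)\,\rho\wedge\theta_{\psi_t}^i\wedge\theta_{\psi_0}^{n-1-i},$$
whose absolute value is at most $(1+o(1))n\kappa t$. It follows that $\mathcal H_1(\psi_1)\le2n\kappa+o(1)$. By (5.1),
$$\mathcal F(1)\le(1-\tfrac1T)\mathcal F(0)+\tfrac1T\mathcal F(T)+2n\kappa/\Lambda.$$

**The general case.** The hypotheses also hold for $\theta_j=\theta+\omega_Y/j$, after enlarging $\rho'$, and $\kappa_j\to\kappa$. It suffices to show that $\mathcal F_j(t)\to\mathcal F(t)$. Fixed test functions give $\liminf\mathcal F_j\ge\mathcal F$.

Conversely, take almost maximizers $u_j$ with $\sup u_j=0$. Pass to a subsequence converging in $L^1$ to a $\theta$-psh function $u$. For continuous $h\ge u$, Hartogs' lemma gives $u_j\le P_{\theta_j}h+o(1)$, where $P$ denotes the psh envelope.

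These envelopes are uniformly bounded and decrease to $P_\theta h$. Bedford–Taylor convergence therefore gives
$$\limsup E_j(u_j)\le E(P_\theta h)\le\mathcal F(t)+\frac1\Lambda\log\int e^{\Lambda h}\Omega_t.$$
Let $h\downarrow u$, and use $\int e^{\Lambda u_j}\Omega_t\to\int e^{\Lambda u}\Omega_t$. ∎

## 6. Proof of Theorem 2

Keep the hypotheses of Theorem 2. We may take $\alpha=dd^c\log dV+\beta$ and $\psi^\sharp\le0$.

### 6.1. The models

Subtract a constant from $\xi$ so that its approximations (F2) satisfy $\xi\le\xi_\nu\le0$. Put $\chi_\nu=(1-1/\nu)\xi_\nu$. By (F1) and (F2), there are $k_\nu\to\infty$ and positive $\varepsilon_\nu\to0$ with
$$\xi\le\chi_\nu\le0,\qquad e^{\chi_\nu-\xi}\in L^{k_\nu},\qquad\beta+dd^c\chi_\nu\ge-\tfrac12\varepsilon_\nu\omega.$$
Set $\alpha_\nu=\alpha+\varepsilon_\nu\omega$. On a log resolution $\pi:Y\to X$, depending on $\nu$, write
$$\pi^*(\beta+\varepsilon_\nu\omega+dd^c\chi_\nu)=\beta'+[F].$$
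Here $\beta'$ is smooth and semipositive, and $F+K_{Y/X}$ has simple normal crossing support.

Because of the factor $1-1/\nu$, there is $0<\eta<1$ with $\operatorname{ord}_P\xi\ge F_P+\eta$ for every component $P$ of $F$. Put
$$B=\sum_P\min(F_P,1-\eta)P,\qquad\Gamma=F-B.$$
By (2.2), any quasi-psh function $\psi$ on an open subset of $Y$ satisfies
$$e^{\psi-\xi}\in L^{1-}\ \Longrightarrow\ \operatorname{ord}_P\psi\ge\Gamma_P\ \text{ for all }P.\tag{6.1}$$

Apply this to $\psi^\sharp+\log|\mathrm{Jac}\,\pi|^2$. It shows that $\pi^*\alpha+K_{Y/X}-\Gamma$ is pseudoeffective. Hence
$$K_Y+B+\beta'\equiv\pi^*\alpha_\nu+K_{Y/X}-\Gamma$$
is big. Take $q,g,N$ from (F5), and put $\mu=\pi q$ and $\theta=g^*\omega_Z$. Define $V_\nu$ by
$$\mu^*\alpha_\nu+dd^cV_\nu=\theta+[N+q^*(\Gamma-K_{Y/X})].$$
Any negative components on the right are $\mu$-exceptional. So $V_\nu$ descends to an $\alpha_\nu$-psh function on $X$, which we normalize to be nonpositive. The map $u\mapsto u+V_\nu$ identifies $\theta$-psh functions on $Y'$ with $\alpha_\nu$-psh functions on $X$ that are at most $V_\nu+O(1)$.

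**Lemma 7.**

1. *We have $e^{V_\nu-\chi_\nu}\in L^{1+}(X)$. Moreover,*
$$dd^c\log\mu^*(e^{V_\nu-\chi_\nu}dV)=\theta+\rho_0-\rho',$$
*where $\rho_0,\rho'\ge0$ and $\int\rho_0\wedge\theta^{n-1}=0$.*
2. *Let $U\subset Z$ be open. Let $\psi$ be a weight on $K_{Y'}+\mu^*(\beta+\varepsilon_\nu\omega)$ over $g^{-1}(U)$, with $e^{\psi-\xi}\in L^{1-}$. Then $\psi-\log|\mathrm{Jac}\,\mu|^2-V_\nu$ is locally bounded above.*
3. *If $\psi$ is $\alpha_\nu$-psh on $X$ and $e^{\psi-\xi}\in L^{1-}$, then $\psi\le V_\nu+O(1)$.*

*Proof.* (1) On $Y$ the measure has density at most $C|s_B|^{-2}$. The formula holds with $\rho_0=[N+K_{Y'/Y}]$ and $\rho'=q^*(\beta'+[B])$. The intersection number vanishes because $N+K_{Y'/Y}$ is $g$-exceptional.

(2) Outside a subset of codimension at least two, $Z$ is identified with an open subset of $Y$. There the function is $\omega_Z$-psh by (6.1). Since $Z$ is normal, it extends as an $\omega_Z$-psh function.

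(3) Apply (2) to $\psi+\log|\mathrm{Jac}\,\mu|^2$. ∎

### 6.2. Passing to the limit

**Proposition 8.** *For every $k>0$ there is $\nu$ with $e^{k(V_\nu-\psi_{\min})}\in L^1(X)$.*

*Proof.* Let $\Phi_\nu$ be the upper envelope of the $\alpha_\nu$-psh functions $\psi\le0$ with $\psi\le V_\nu+O(1)$. Compactness of $\theta$-psh functions gives $\Phi_\nu=V_\nu+O(1)$. By Lemma 7(3), $\psi^\sharp\le\Phi_\nu\le0$. Pass to a subsequence converging in $L^1$ and almost everywhere to an $\alpha$-psh function $\Phi$.

**Step 1: a common majorant.** We claim that for each $r<1$ there is $G_r\in L^r(X)$ with
$$e^{\Phi_\nu-\xi}\le G_r\qquad\text{for all large }\nu.\tag{6.2}$$

Choose $r<r_1<r_2<1$, and an index $i$ with $1/r_1+1/k_i\le1/r$. For large $\nu$, Lemma 7(1) and Hölder's inequality give $e^{\Phi_\nu-\xi}\in L^{r_2}$. Hence $e^{\Phi_\nu-\chi_i}\in L^{r_2}$.

Work on the fixed resolution $Y$ of $\chi_i$. Let $F_P$ and $j_P$ be the coefficients of $F$ and $K_{Y/X}$. By (2.2),
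$$\operatorname{ord}_P\Phi_\nu\ge\Delta_P:=\max\{0,\ F_P-(1+j_P)/r_2\}.$$
The functions $\Phi_\nu-\log|s_\Delta|^2$ are uniformly quasi-psh, and their integrals are bounded above. Thus $e^{\Phi_\nu}\le C|s_\Delta|^2$ uniformly in $\nu$.

Since $r_1(\Delta_P-F_P)+j_P>-1$, we have $|s_\Delta|^2e^{-\chi_i}\in L^{r_1}(X)$. So $G_r=C|s_\Delta|^2e^{-\xi}$ satisfies (6.2).

In particular $e^{\Phi-\xi}\in L^{1-}$, and Lemma 7(3) gives $\Phi\le\Phi_\nu$. Thus $h_\nu=\Phi_\nu-\Phi$ is nonnegative and tends to zero almost everywhere.

**Step 2: choice of constants.** Let $0<b\le1$ be a uniform Skoda exponent on $X$ for all the forms $\alpha_\nu$. Choose, independently of $\nu$,
$$c>1+\frac{(1+2b)k}b,\qquad l=\frac{c+1}b,\qquad\kappa_1=\frac1{(n+1)l^{n+1}},\qquad a=\frac{\kappa_1}{4n}.$$
Apply Lemma 6 on $Y'$ to
$$\Omega=e^{(1-a)V_\nu+a\psi^\sharp-\chi_\nu}\mu^*dV,\qquad w_t=\max(\Phi,\Phi_\nu-t)-V_\nu.$$
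By Lemma 7(1), its hypotheses hold with
$$c'=1-a,\qquad\rho=\rho_0+a\big(\theta+dd^c(\psi^\sharp-V_\nu)\big).$$
Thus $\kappa=a$, $\Lambda=c+1-a\ge1$, and $\Omega_t=e^{c\min(h_\nu,t)}\Omega_0$.

**Step 3: the initial slope.** Choose a bounded $\theta$-psh function $u$ with $\int e^{\Lambda u}\Omega_0=1$ and $E(u)\ge\mathcal F(0)-1/\nu$. With $\psi=u+V_\nu$,
$$e^{\Lambda u}\Omega_0=e^{\Lambda\psi-c\Phi_\nu+a\psi^\sharp-\chi_\nu}dV.$$
Since $\Phi_\nu,\chi_\nu\le0$, we get $\int e^{\Lambda\psi+a\psi^\sharp}dV\le1$. Jensen's inequality and compactness give $\sup\psi\le C_1$, independently of $\nu$. Hence $\psi\le\Phi_\nu+C_1$, and
$$e^{\Lambda u}\Omega_0\le e^{\Lambda C_1}\,G_r^{1-a}\,(e^{\psi^\sharp-\xi})^a\,dV.$$
For $r$ close to $1$, the right side is a finite measure independent of $\nu$. Dominated convergence gives $\int e^{\Lambda u}\Omega_1\to1$. Therefore $\mathcal F(1)-\mathcal F(0)\ge-o(1)$.

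Fix $\nu$ large. Lemma 6 now yields
$$\mathcal F(T)\ge\mathcal F(0)-\kappa_1T\qquad(T\ge1).\tag{6.3}$$

**Step 4: integrability.** From now on, constants may depend on $\nu$ but not on $T$. By (6.3), there is a bounded $\theta$-psh function $u$ with
$$\int e^{\Lambda u}\Omega_T=1,\qquad E(u)\ge-\kappa_1T-C.$$
Since $\Omega_T\ge\Omega_0$, Jensen's inequality again gives $u\le C$. The definition of $E$ then gives
$$\int|u|\,\mathrm{MA}(u)\le(n+1)\kappa_1T+C.$$

Let $w=P_\theta(lu)$; this use of envelopes is familiar from work of Darvas, Di Nezza and Lu. The measure $\mathrm{MA}(w)$ is carried by $\{w=lu\}$ [GLZ]. The function $w/l\le u$ is $\theta$-psh, and $\theta_w\le l\,\theta_{w/l}$. On the contact set, the maximum principle therefore gives
$$\mathrm{MA}(w)\le l^n\mathrm{MA}(w/l)\le l^n\mathrm{MA}(u).$$
Consequently
$$-\sup w\le\int(-w)\,\mathrm{MA}(w)\le l^{n+1}\int|u|\,\mathrm{MA}(u)\le T+C.$$

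By compactness, $\sup_X(w+V_\nu)\ge-T-C$. Apply (F1) on $X$ to $w+V_\nu\le lu$. Since $bl\ge\Lambda$ and $u\le C$, we obtain $\int_Xe^{-\Lambda u}dV\le Ce^T$. The Cauchy–Schwarz inequality gives
$$\int_X(\Omega_T/dV)^{1/2}dV\le Ce^{T/2}.$$
But $\Omega_T\ge C^{-1}e^{c\min(h_\nu,T)+\psi^\sharp}dV$. Hence
$$\int_{\{h_\nu\ge T\}}e^{\psi^\sharp/2}dV\le Ce^{-(c-1)T/2}.$$
Since $e^{-b\psi^\sharp}\in L^1$, Hölder's inequality gives
$$\operatorname{Vol}\{h_\nu\ge T\}\le C\exp\Big(-\frac{(c-1)b}{1+2b}\,T\Big).$$
By the choice of $c$, the function $e^{kh_\nu}$ is integrable. Finally, $V_\nu-\psi_{\min}\le h_\nu+C$. ∎

*Proof of Theorem 2.* The first assertion follows from Proposition 8 and Lemma 7(3).

If $e^{-\xi}\in L^1$, then $e^{-\xi}\in L^{1+}$ by (F1), so we may take $\psi^\sharp=\psi_{\min}$. Apply the first assertion to a minimal potential $\psi_{\min,\varepsilon}$ of $\alpha+\varepsilon\omega$. On the blow-up of a point $x$, (2.2) gives
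$$0\le\operatorname{ord}_x\psi_{\min}-\operatorname{ord}_x\psi_{\min,\varepsilon}\le n/k,$$
where $\operatorname{ord}_x$ is the Lelong number at $x$. The difference decreases as $\varepsilon\downarrow0$, and $k$ is arbitrary. ∎

## 7. Proof of Theorem 1

The condition on $\sigma$ is preserved by a modification $\mu$ for which the strict transform $D'$ of $D$ is smooth. Indeed, let $J$ be the Jacobian of $D'\to D$. The pullback of $\sigma$ as a pluricanonical form is $J^m\mu^*\sigma$, and change of variables gives $J\mu^*I_j\subset\mathcal I(\mu^*\varphi_j|_{D'})$.

### Cases (C) and (B)

Assume (C). Use §6 with $\xi=\varphi+\log|s|^2$, so that $\{\alpha\}=\frac1mc_1(M)$. We first show that, for every $\nu$,
$$\tau\le V_\nu|_D+C_\nu.\tag{7.1}$$

Blow up $Y'$ so that $D'=\{s'=0\}$ is smooth, and write $\mu^*s=s's''$. On a small connected Stein open set $U\subset Z$, choose a holomorphic function $f\not\equiv0$ that vanishes on $g(D')$ and satisfies $|f|\le1$. Then $(\varphi_j,\varphi_j+\log|f|^2)$ is a $1$-pair on $g^{-1}(U)$.

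After shrinking $U$, Proposition 5 extends the pullback of $\sigma$ to a section $S$. If $S\equiv0$, there is nothing to prove over $U$. Otherwise, by (4.1), the weight $\psi=\frac1m\log|S|^2+\log|s''|^2$ satisfies the hypothesis of Lemma 7(2). Thus
$$\psi-\log|\mathrm{Jac}\,\mu|^2\le V_\nu+C$$
locally. By adjunction, the left side restricts to $\tau+O(1)$ on a dense Zariski open subset of $D'$. Finitely many such sets $U$ cover $Z$, which proves (7.1).

The integrability in (C) and (2.2) show that $\psi^\sharp$ has positive Lelong number along every component of $D$. Normalize $\psi^\sharp\le\psi_{\min}$. For some $0<\delta\le1$, the weights
$$\phi=(m-1)\psi_{\min}+\varphi,\qquad\phi^\flat=(m-1)\psi^\sharp+\varphi$$
then form a $\delta$-pair on $M-K_X-D$. Here we use $m\ge2$.

Choose $0<a<1$ such that (2.4) holds with $p=1+4a$. Choose $r>1$ with
$$r(1+2a)\le1+4a,\qquad r(1-a\delta)<1.$$
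By Proposition 8, we can then choose $\nu$ such that $\phi^{(\nu)}=(m-1)V_\nu+\varphi$ satisfies
$$e^{(1+2a)(\phi^{(\nu)}-\phi)}\in L^{r/(r-1)}.$$

By (7.1), (2.4) and (F3), there are local extensions $S_i$ of $\sigma$ for which $|S_i|^2e^{-(1+4a)\phi^{(\nu)}}|s|^{-2}(\log|s|)^{-2}$ is integrable. Our choice of $r$ gives
$$|S_i|^2e^{-(1+2a)\phi^{(\nu)}}|s|^{-2+2a\delta}\in L^r_{\rm loc}.$$
Hölder's inequality yields (3.1). Lemma 3 with $W'=W=X$ proves (C).

Under (B), take a weight $\psi'$ on $K_X+(1-\delta)D$. Then $\psi^\sharp=\psi'+\delta\log|s|^2+\varphi$ satisfies (C).

### Case (A)

We may assume $\delta\le1$. Choose weights $\varphi_j'$ on $L_j-\delta D$, and replace $\varphi_j$ by
$$\max(\varphi_j,\ \varphi'_j+\delta\log|s|^2).$$
This does not change $\varphi_j|_D$, and now each $\varphi_j$ belongs to a $\delta$-pair.

If $m=1$, apply (2.4), (F3) and Lemma 3. If $X$ is projective, apply Proposition 5 with $U$ a point.

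In general, let $m\ge2$. An extension on a modification descends to $X$ by Hartogs' theorem. So we may assume that $X$ itself has a morphism $g:X\to R$ as in (F6).

Proposition 5 gives extensions satisfying (4.1) over the members of an open cover of $R$. If they agree on overlaps, we are done. Otherwise some difference $S\not\equiv0$ vanishes on $D$ and satisfies (4.1). We show that (C) then holds.

Put $\xi=\varphi+\log|s|^2$. Since $S$ vanishes on $D$, we have $|S|^{2/m}|s|^{-2}\in L^{1+}$. Taking a geometric mean with (4.1) gives $|S|^{2/m}e^{-\xi}\in L^{1+}$. By Fubini's theorem and (F7), we obtain the $m$-Bergman weight $\psi$ on $\frac1mM-g^*K_R$. We need two estimates for it.

*First estimate.* On a general fibre, the integrable sections form a vector space of dimension at most some fixed $d$. Choose a basis $S_i$ in its unit ball that maximizes the absolute value of the determinant. By Cramer's rule, every element of the unit ball has coefficients of modulus at most $1$. Since $2/m\le1$, it follows that
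$$e^\psi\le\sum_i|S_i|^{2/m},\qquad\int_{X_y}e^{\psi-\xi}\le d.\tag{7.2}$$
Hence, for any local holomorphic function $f\not\equiv0$ on $R$ and small $\eta>0$,
$$|f\circ g|^{-\eta}e^{\psi-\xi}\in L^1_{\rm loc}.\tag{7.3}$$

*Second estimate.* Let $\mathcal J$ be the ideal of germs $h$ with $|h|^{2/m}e^{-\xi}$ integrable. Strong openness, applied to $\xi+(1-\frac1m)\log|h|^2$, shows that such a germ has $|h|^{2/m}e^{-p\xi}$ integrable for some $p>1$.

Together with (2.1), this shows that $\mathcal J$ is the sum of the analogous ideals for the weights $\frac\nu{\nu-1}\xi_\nu$. Those ideals are direct images of divisorial sheaves on log resolutions. So $\mathcal J$ is coherent by the Noetherian property, and $|\mathcal J|^{2/m}e^{-\xi}\in L^{1+}$.

By (7.2) and the local extension statement in (F7), we have $e^\psi\le C_y|\mathcal J|^{2/m}$ on almost every fibre. On a principalization of $\mathcal J$, it follows that
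$$\operatorname{ord}_P\psi\ge\tfrac1m\operatorname{ord}_P\mathcal J$$
for every divisor $P$ dominating $R$. Indeed, almost every transversal disc in the fibres computes $\operatorname{ord}_P\psi$.

Locally on $R$, choose $f\not\equiv0$ whose pullback vanishes to sufficiently high order on the remaining components of the divisor of $\mathcal J$. Then $|f\circ g|\,e^\psi\le C|\mathcal J|^{2/m}$, so
$$|f\circ g|\,e^{\psi-\xi}\in L^{1+}.\tag{7.4}$$

A geometric mean of (7.3) and (7.4) gives $e^{\psi-\xi}\in L^{1+}$. Since $K_R$ is pseudoeffective, it has a weight $\psi_R$. Then $\psi^\sharp=\psi+g^*\psi_R$ satisfies (C). This completes the proof. ∎
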